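\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{\sc Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\thick}{\mathrm{thick}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\dR}{\widehat{\mathrm{dR}}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\BAR}{Bar}
\DeclareMathOperator{\fib}{fib}
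\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator*{\colim}{colim}

\title{Morita rigidity of commutative dg algebras and ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Morita equivalent commutative differential graded algebras over a field of characteristic zero are quasi-isomorphic, with no boundedness or finiteness assumption. More generally, a Morita equivalence between commutative ring spectra with trivial mod $p$ homology for all $p$ is an equivalence of associative ring spectra twisted by an invertible module. The proof rests on an index theorem for unbounded commutative dg algebras. The hypothesis on mod $p$ homology cannot be dropped: for every prime $p$, we construct Morita equivalent $E_\infty$-algebras over $\FF_p$ with non-isomorphic homotopy groups.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

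\paragraph*{\bf Morita equivalences between commutative rings}
Two commutative rings with equivalent categories of modules are isomorphic, since a commutative ring is the centre of its category of modules. Does this remain true for commutative differential graded (dg) algebras, or for commutative ring spectra? Geometrically, one asks whether a non-connective affine scheme is determined by its category of quasi-coherent sheaves once the tensor product has been forgotten.

\medskip

The classical argument does not apply, because the derived centre is the Hochschild cochain complex, which is much larger than the ring. By derived Morita theory \cite{SS03}, one has to determine the compact generators of the category of modules whose endomorphism ring admits a commutative structure. Nothing is assumed about how this structure relates to that of the base ring.

\medskip

We answer both questions. The answer is positive for commutative dg algebras in characteristic zero and negative for commutative ring spectra. Moreover, a counterexample with inequivalent underlying ring spectra must have non-trivial mod $p$ homology for some prime $p$.

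\medskip

\paragraph*{\bf Context and historical overview}
Rickard \cite{Ric89} proved that the centre of an ordinary ring is a derived invariant, which settles the discrete case. Yekutieli \cite{Yek99} and Rouquier--Zimmermann \cite{RZ03} described the tilting complexes over a commutative ring, and Yekutieli \cite{Yek13} studied invertible modules over connective commutative dg rings. These descriptions rest on Nakayama's lemma in the lowest non-zero degree, which is not available for unbounded or periodic rings. One non-connective case comes from modular representation theory: Carlson \cite{Car98} showed that a module over a $p$-group whose stable endomorphisms are scalars is invertible in the stable category.

\medskip

Even when two commutative dg algebras are quasi-isomorphic as associative algebras, it is not obvious that they are so as commutative algebras. This folklore problem was solved in characteristic zero by Campos--Petersen--Robert-Nicoud--Wierstra \cite{CPRW24}. To our knowledge, the question with the weaker hypothesis of Morita equivalence has remained open.

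\medskip

Chromatic homotopy theory shows that there can be no purely formal proof. Let $E$ be a Lubin--Tate theory of height $n$. By the affineness theorem of Hopkins--Lurie \cite[Section~5.4]{HL13}, see also \cite[Theorem~B]{BCSY24}, the commutative algebras $E^{BC_p}$ and $E[C_p]$ have equivalent categories of \emph{$K(n)$-local} modules. Their ranks over $E$ are $p^n$ and $p$.

\medskip

\paragraph*{\bf Rigidity at finite height}
Our first result shows that this cannot happen for the full categories of modules. Its hypothesis is satisfied by all rational rings, all $L_n$-local rings, and all algebras over $KO$ or $TMF$.

\medskip

\noindent\textbf{Theorem \ref{thm:main}.}
\emph{Let $A$ and $B$ be commutative ring spectra, with $A\otimes\FF_p=0$ for every prime $p$. Every equivalence $\Mod(B)\simeq\Mod(A)$ sends $B$ to an invertible $A$-module. In particular, $A$ and $B$ are equivalent as associative ring spectra.}

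\medskip

Together with \cite{CPRW24}, this gives the following.

\medskip

\noindent\textbf{Theorem \ref{thm:cdga}.}
\emph{Two commutative dg algebras over a field $k$ of characteristic zero are Morita equivalent over $k$ if and only if they are quasi-isomorphic as commutative dg algebras.}

\medskip

The proof of Theorem~\ref{thm:main} has two steps. We first show that the image $M$ of $B$ has invertible Euler characteristic. This splits off the unit from $\End_A(M)$, and a growth argument involving both tensor products shows that the complement vanishes. The first step uses the following index theorem, where $K$ is a rational graded field.

\medskip

\noindent\textbf{Theorem \ref{thm:index}.}
\emph{Let $A$ be an augmented commutative $K$-algebra, let $Y$ be a perfect $A$-module, and let $N$ belong to the thick subcategory of $\Mod(A)$ generated by $K$. Then
\[\chi(Y\otimes_AN)=\chi(Y\otimes_AK)\,\chi(N)\ .\]}

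The formula is immediate if $Y$ is an iterated extension of shifts of $A$, or if $N$ is an iterated extension of shifts of $K$. The difficulty is that both are only retracts of such modules. We handle it with the Hodge decomposition of negative cyclic homology.

\medskip

\paragraph*{\bf A counterexample at infinite height}
Our last result imitates the $K(n)$-local example above over $\FF_p$, with no localisation.

\medskip

\noindent\textbf{Theorem \ref{thm:counter}.}
\emph{Let $q,r>1$ be powers of a prime $p$ and let $\kappa=\FF_p[v^{\pm1}]$, with $|v|=2$. There are Morita equivalent $E_\infty$-algebras $A$ and $B$ over $\kappa$ whose underlying modules are $\kappa^{\oplus r}$ and $\kappa^{\oplus q}$.}

\medskip

Over $\kappa$, the additive group carries, besides the Frobenius, a Verschiebung endomorphism which is invisible on homotopy groups. The algebra $A$ consists of the functions on the kernel of their sum, and the second tensor product on $\Mod(A)$ is convolution.

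\medskip

\paragraph*{\bf Applications}
We describe all the equivalences between the module categories of Theorem~\ref{thm:main} in Corollary~\ref{cor:picard}. In characteristic zero, a linear stable category has, up to equivalence, at most one tensor product whose unit is a compact generator (Corollary~\ref{cor:tensor}). In characteristic $p$, the algebra $A$ above is smooth and proper over $\kappa$ without being \'etale (Remark~\ref{rem:smooth}).

\medskip

\paragraph*{\bf Conventions}
We work with $\infty$-categories \cite{HA}. Gradings are homological, all constructions are derived, and algebras are unital. For ring spectra, commutative means $E_\infty$. Over a field of characteristic zero, we identify commutative algebras with unbounded commutative dg algebras \cite[Section~7.1.4]{HA}. We write $\thick_A(X)$ for the thick subcategory of $\Mod(A)$ generated by $X$. The category $\Perf(A)=\thick_A(A)$ of perfect modules consists of the compact objects, which are also the dualisable ones.

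\section{Euler characteristics over commutative dg algebras}

All algebras in this section are commutative and rational. We recall the Hodge decomposition, prove a nil-invariance property of de Rham cohomology for unbounded algebras, and deduce the index theorem.

\subsection{The Hodge decomposition}
For a morphism $S\to R$ with cotangent complex $L_{R/S}$, we set
\[\Omega^j_{R/S}=\Sym^j_R\big(L_{R/S}[1]\big)\ ,\]
and we omit $S$ when it is $\QQ$. On a semi-free model, these complexes carry the internal differential $d$ and the de Rham differential $\delta\colon\Omega^j\to\Omega^{j+1}$, which has degree $1$. We use two standard facts about the Hochschild mixed complex $\HH$.

\begin{enumerate}
\item[(H1)] An $(R,R')$-bimodule which is perfect over $R'$ induces a morphism $\HH(R)\to\HH(R')$ in the derived category of mixed complexes. This extends the functoriality for morphisms of algebras, is compatible with composition, and is additive on exact triangles of bimodules \cite[Section~2]{Kel98}.
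\item[(H2)] For a semi-free extension $S\to R$, the map $a_0[a_1|\cdots|a_j]\mapsto\frac1{j!}a_0\,\delta a_1\cdots\delta a_j$ is a natural quasi-isomorphism
\[\HH(R/S)\longrightarrow\Big(\bigoplus_{j\geqslant0}\Omega^j_{R/S},\,d,\,\delta\Big)\]
of mixed complexes and of commutative $R$-algebras \cite[Section~5.4]{Lod98}.
\end{enumerate}

The second fact needs no boundedness assumption. Indeed, give weight $0$ to $S$ and, inductively, give each generator a positive weight larger than those of the monomials in its differential. This defines exhaustive increasing filtrations, bounded below, on both sides. On the associated graded complexes one gets the Hochschild--Kostant--Rosenberg map of a free graded commutative algebra, tensored with $S$.

\begin{definition}[Completed de Rham complex]
Let $u$ be a variable of degree $-2$. The \emph{completed de Rham complex} of $R$ is
\[\dR(R)=\Big(\prod_{j\geqslant0}\Omega^j_R\,u^j,\ d+u\delta\Big)\ .\]
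Under (H2), it is a subcomplex of the negative cyclic complex $\HH(R)[[u]]$.
\end{definition}

\subsection{Nil-invariance}

\begin{definition}[Graded field]
A \emph{graded field} is a non-zero rational commutative algebra $K$ such that every non-zero homogeneous element of $\pi_*K$ is invertible.
\end{definition}

The ring $\pi_*K$ is then concentrated in even degrees, and every $K$-module is a sum of shifts of $K$. A perfect $K$-module $\bigoplus_iK[n_i]$ has a well-defined \emph{Euler characteristic} $\chi=\sum_i(-1)^{n_i}\in\mathbb Z$.

\medskip

For the rest of this section, we fix a graded field $K$ and an augmented commutative $K$-algebra $A$. We denote by
\[R^\bullet=K^{\otimes_A(\bullet+1)}\]
the \v Cech nerve of the augmentation. The coaugmented cosimplicial algebra $K\to K\otimes_AR^\bullet$ is split.

\begin{definition}[Descendable augmentation, after \cite{Mat16}]
The augmentation $A\to K$ is \emph{descendable} if $A$ lies in the thick subcategory of $\Mod(A)$ generated by all $K$-modules. In this case every $A$-module $X$ lies in that subcategory, as one sees by tensoring with $X$.
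\end{definition}

The next statement is an unbounded commutative analogue of Goodwillie's theorem \cite{Goo85}. The descent argument in its proof is due to Bhatt \cite{Bha12}, see also \cite[Theorem~3.1]{BMS19}.

\begin{proposition}\label{prop:nil}
If $A\to K$ is descendable, then the unit induces a quasi-isomorphism $\dR(K)\to\dR(A)$.
\end{proposition}

\begin{proof}
We first claim that, for every $A$-module $X$ and every $i\geqslant0$, the map
\[X\otimes_A\Omega^i_{A/A}\longrightarrow\Tot\big(X\otimes_A\Omega^i_{R^\bullet/A}\big)\]
is an equivalence. The modules $X$ with this property form a thick subcategory, so we may assume that $X$ is a $K$-module. Then $X\otimes_A\Omega^i_{R^\bullet/A}\simeq X\otimes_K\Omega^i_{(K\otimes_AR^\bullet)/K}$, and the claim follows from the splitting.

For an $A$-algebra $R$, the transitivity triangle gives $\Omega^j_R$ a natural finite filtration with graded pieces $\Omega^{j-i}_A\otimes_A\Omega^i_{R/A}$. The claim therefore implies $\Omega^j_A\simeq\Tot\Omega^j_{R^\bullet}$ for all $j$. Since $\dR$ is complete for the filtration by $j$, we get
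\[\dR(A)\simeq\Tot\dR(R^\bullet)\ .\]

It remains to prove that $\dR(K)\to\dR(R^n)$ is a quasi-isomorphism for each $n$. By (H2), we have equivalences of commutative $K$-algebras
\[K\otimes_AK\simeq K\otimes_A\HH(A/K)\simeq\Sym_K\big(K\otimes_AL_{A/K}[1]\big)\ .\]
So $R^n\simeq(K\otimes_AK)^{\otimes_Kn}$ has the form $K\otimes\Sym(W)$, for a graded $\QQ$-vector space $W$. Its algebra of forms is $\Omega^\bullet_K\otimes\Sym(W\oplus\delta W)$. On the part of word length $w>0$ in $W\oplus\delta W$, contraction with the Euler vector field, divided by $wu$, is a contracting homotopy for $d+u\delta$. It lowers the form degree by exactly one, so it extends to the product defining $\dR(R^n)$. The part of word length $0$ is $\dR(K)$.
\end{proof}

\subsection{The index theorem}
The following lemma reduces the general case to the descendable one.

\begin{lemma}\label{lem:approx}
For every $N\in\thick_A(K)$, there is a morphism of augmented commutative $K$-algebras $A\to A'$, with $A'\to K$ descendable, such that $N$ is the restriction of an object of $\thick_{A'}(K)$.
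\end{lemma}

\begin{proof}
Let $A_n=\lim_{\Delta_{\leqslant n}}R^\bullet$. These algebras form a tower under $A$, with $A_0=K$. The $A_n$-module $A_n$ is a finite limit of modules $R^i$, and $A_n$ acts on each $R^i$ through $R^0=K$. So $A_n\to K$ is descendable.

The algebras $S_n=K\otimes_AA_n$ are the partial totalisations of the split cosimplicial algebra $K\otimes_AR^\bullet$. The embedding of commutative $K$-algebras into their pro-category preserves finite limits and split totalisations. Hence $K\to\{S_n\}_n$ is an equivalence of pro-objects, see also \cite[Section~3]{Mat16}. There are natural equivalences
\[K\otimes_{A_n}K\simeq K\otimes_{S_n}(K\otimes_AK)\ ,\]
and pushouts of towers are computed levelwise in the pro-category. So $K\otimes_AK\to\{K\otimes_{A_n}K\}_n$ is an equivalence of pro-objects too. Applying $\Hom_K(-,K)$ gives
\begin{equation}\label{eq:end}
\colim_n\End_{A_n}(K)\simeq\End_A(K)\ .
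\end{equation}

Let $\mathcal T$ be the colimit of the stable categories $\thick_{A_n}(K)$ along the restriction functors. It is generated by $K$ as a thick subcategory. It is idempotent complete, because an idempotent in its homotopy category comes from a finite stage. By \eqref{eq:end}, the functor $\mathcal T\to\Mod(A)$ is fully faithful. Its image is therefore a thick subcategory containing $K$, so it contains $N$.
\end{proof}

\begin{theorem}\label{thm:index}
Let $A$ be an augmented commutative algebra over a graded field $K$. For all $Y\in\Perf(A)$ and $N\in\thick_A(K)$, we have
\[\chi(Y\otimes_AN)=\chi(Y\otimes_AK)\,\chi(N)\ .\]
\end{theorem}

\begin{proof}
Replacing $A$ by the algebra $A'$ of Lemma~\ref{lem:approx} and $Y$ by $A'\otimes_AY$ changes neither side. So we may assume that $A\to K$ is descendable.

Through the unit $\iota\colon K\to A$, both $N$ and $K$ are $(A,K)$-bimodules which are perfect over $K$. By (H1), they induce morphisms $h_N,h_K\colon\HH(A)\to\HH(K)$. The projection $\mathrm{pr}\colon\HH(K)\to\Omega^0_K=K$ is a morphism of mixed complexes, where $K$ has the trivial mixed structure. We set
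\[\varphi=\mathrm{pr}\circ\big(h_N-\chi(N)\,h_K\big)\ \colon\ \HH(A)\longrightarrow K\ .\]
As a $K$-module, $N$ is a finite sum of shifts of $K$. By additivity, $\varphi\circ\HH(\iota)=0$.

Viewed as a $(\QQ,A)$-bimodule, $Y$ sends $1$ to a class $\mathrm{ch}(Y)\in H_0\big(\HH(A)[[u]]\big)$. Using (H2), we represent it by a cycle $\sum_{i\geqslant0}x_iu^i$, where each $x_i=\sum_jx_i^j$ is a \emph{finite} sum of elements $x_i^j\in\Omega^j_A$. By (H1),
\begin{equation}\label{eq:defect}
\varphi(x_0)=\chi(Y\otimes_AN)-\chi(N)\,\chi(Y\otimes_AK)\quad\text{in }\pi_0K\ .
\end{equation}

The differential $d+u\delta$ preserves $j-i$. So, for each $m\geqslant0$, the element
\[y_m=\sum_{i\geqslant0}x_i^{m+i}u^i\]
is a cycle, and $u^my_m$ belongs to $\dR(A)$. By Proposition~\ref{prop:nil}, the class of $u^my_m$ comes from $\dR(K)$. It follows that $u^m\varphi(y_m)=0$ in $H_*\big(K[[u]]\big)=(\pi_*K)[[u]]$. This module has no $u$-torsion, so $\varphi(y_m)=0$. Reducing modulo $u$, we find $\varphi(x_0^m)=0$ in $\pi_0K$.

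Only finitely many $x_0^m$ are non-zero, so $\varphi(x_0)=0$. Since $\pi_0K$ has characteristic zero, \eqref{eq:defect} gives the result.
\end{proof}

\section{Morita rigidity}

In this section, we view a Morita equivalence as one category with two tensor products, and we compare them at the points of the ring.

\subsection{Points}

\begin{definition}[Point]
A \emph{point} of a commutative ring spectrum $A$ is a morphism of commutative ring spectra $A\to R$, where $R$ is either a graded field or a Lubin--Tate theory of height $n\geqslant1$ over an algebraically closed field.
\end{definition}

The next statement follows from the nilpotence theorem and from the work of Burklund--Schlank--Yuan. We give the deduction in Appendix~\ref{app}.

\begin{proposition}\label{prop:points}
Suppose that $A\otimes\FF_p=0$ for every prime $p$. For every non-zero $P\in\Perf(A)$, there is a point $A\to R$ such that $P\otimes_AR\neq0$.
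\end{proposition}

For a Lubin--Tate theory $R$, let $R/\mathfrak m$ be the iterated cofibre of $p,u_1,\ldots,u_{n-1}$ on $R$. For a graded field, let $R/\mathfrak m=R$.

\begin{definition}[Rank at a point]
The \emph{rank} $\rho(Y)$ of a perfect $A$-module $Y$ at a point $A\to R$ is the length of the graded $\pi_*R$-module $\pi_*(Y\otimes_AR/\mathfrak m)$.
\end{definition}

The rank is invariant under shifts, additive on direct sums, and subadditive on exact triangles. Since $\rho(A)=1$, it is finite. By Nakayama's lemma, $\rho(Y)=0$ if and only if $Y\otimes_AR=0$.

\subsection{Two tensor products on one category}
We fix commutative ring spectra $A$ and $B$, with $A\otimes\FF_p=0$ for all $p$, and an equivalence $\Mod(B)\simeq\Mod(A)$. Let $M$ be the image of $B$. Since $B\simeq\End_A(M)$ is an $A$-module, we also have $B\otimes\FF_p=0$ for all $p$. So the situation is symmetric in $A$ and $B$.

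\medskip

The tensor product over $B$ gives a second symmetric monoidal structure $\boxtimes$ on $\Mod(A)$, with unit $M$. We have $\Perf(A)=\thick_A(A)=\thick_A(M)$. Each perfect module $Y$ has a dual $Y^\vee$ for $\otimes_A$ and a dual $Y^*$ for $\boxtimes$. We consider the dimension of each unit with respect to the other product:
\[\tau_A\colon A\to M\otimes_AM^\vee\to A\qquad\text{and}\qquad\tau_B\colon M\to A\boxtimes A^*\to M\ .\]

\begin{proposition}\label{prop:trace}
The maps $\tau_A$ and $\tau_B$ are equivalences.
\end{proposition}

\begin{proof}
By symmetry, it is enough to treat $\tau_A\in\pi_0A$. Let $A\to K$ be a point with values in a graded field. It makes $A_K=A\otimes K$ an augmented $K$-algebra. Tensoring the given equivalence with $\Mod(K)$ gives a $K$-linear equivalence $\Mod(B\otimes K)\simeq\Mod(A_K)$. We obtain a $K$-linear product $\boxtimes$ on $\Mod(A_K)$, with unit $M_K=M\otimes K$. Consider the module
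\[N=(A_K)^*\boxtimes K\ .\]
Since $(A_K)^*$ lies in the thick subcategory generated by $M_K$, the module $N$ lies in the one generated by $M_K\boxtimes K=K$. There are equivalences of $K$-modules
\[M_K^\vee\otimes_{A_K}N\simeq\Hom_{A_K}(M_K,N)\simeq\Hom_{A_K}(A_K,K)\simeq K\ .\]
Theorem~\ref{thm:index} gives $\chi(M^\vee\otimes_AK)\,\chi(N)=1$, so $\chi(M\otimes_AK)=\pm1$. This integer is the image of $\tau_A$ in $\pi_0K$.

If $R$ is a Lubin--Tate theory, then $\pi_0R$ is a domain of characteristic zero. Inverting its non-zero elements gives a morphism from $R$ to a graded field which is injective on $\pi_0$. So $\tau_A$ maps to $\pm1$ at every point of $A$. Its cofibre is then zero by Proposition~\ref{prop:points}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $A$ and $B$ be commutative ring spectra, with $A\otimes\FF_p=0$ for every prime $p$. Every equivalence $\Mod(B)\simeq\Mod(A)$ sends $B$ to an invertible $A$-module. In particular, $A$ and $B$ are equivalent as associative ring spectra.
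\end{theorem}

\begin{proof}
By Proposition~\ref{prop:trace}, the two coevaluation maps split:
\[M\otimes_AM^\vee\simeq A\oplus P\qquad\text{and}\qquad A\boxtimes A^*\simeq M\oplus Q\ .\]
We have to show that $P=0$. Consider the exact contravariant endofunctors of $\Perf(A)$ given by
\[f(Y)=M\otimes_AY^\vee\qquad\text{and}\qquad g(Y)=A\boxtimes Y^*\ .\]

We claim that $Y$, $f(Y)$, and $g(Y)$ generate the same thick subcategory. Since both units generate $\Perf(A)$, every thick subcategory of it is an ideal for both products. As $Y^\vee$ is a retract of $Y^\vee\otimes_AY\otimes_AY^\vee$, and conversely with $Y$ and $Y^\vee$ exchanged, we have $\thick_A(Y^\vee)=\thick_A(Y)$. As $A\in\thick_A(M)$, we also have $\thick_A(M\otimes_AY^\vee)=\thick_A(Y^\vee)$. This proves the claim for $f$, and the case of $g$ is symmetric.

The exact functor $\theta=g\circ f$ satisfies
\[\theta(A)\simeq g(M)\simeq A\qquad\text{and}\qquad\theta(M)\simeq g(A\oplus P)\simeq M\oplus Q\oplus g(P)\ .\]
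By induction, we get
\begin{equation}\label{eq:growth}
\theta^n(M)\simeq M\oplus\bigoplus_{i=0}^{n-1}\theta^i\big(Q\oplus g(P)\big)\ .
\end{equation}

Suppose that $P\neq0$. By Proposition~\ref{prop:points}, there is a point whose rank function satisfies $\rho(P)>0$. The modules of rank zero form a thick subcategory, so the claim gives $\rho\big(\theta^ig(P)\big)\geqslant1$ for all $i$. By \eqref{eq:growth}, we have $\rho\big(\theta^n(M)\big)\geqslant n$.

On the other hand, the perfect modules $Y$ for which the sequence $\rho\big(\theta^n(Y)\big)$ is bounded form a thick subcategory. It contains $A$, since $\theta(A)\simeq A$, and hence it contains $M$. This is a contradiction.

Thus $P=0$. So $M$ is invertible, and the unit $A\to\End_A(M)\simeq B$ is an equivalence of associative ring spectra.
\end{proof}

\subsection{Consequences}

\begin{corollary}\label{cor:picard}
Under the hypotheses of Theorem~\ref{thm:main}, every equivalence $\Mod(B)\to\Mod(A)$ is the extension of scalars along an equivalence of associative ring spectra $B\to A$, followed by the tensor product with an invertible module.
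\end{corollary}

\begin{proof}
After composition with $M^\vee\otimes_A-$, the equivalence sends $B$ to $A$. It is then the extension of scalars along the induced equivalence of endomorphism rings \cite[Section~4.8.5]{HA}.
\end{proof}

Let $k$ be a field of characteristic zero. Two dg $k$-algebras are \emph{Morita equivalent over $k$} if their $\infty$-categories of modules are $k$-linearly equivalent. We use the unital version of \cite[Theorem~A]{CPRW24}: two commutative dg $k$-algebras which are quasi-isomorphic as associative dg algebras are quasi-isomorphic as commutative dg algebras.

\begin{theorem}\label{thm:cdga}
Two commutative dg algebras over a field $k$ of characteristic zero are Morita equivalent over $k$ if and only if they are quasi-isomorphic as commutative dg algebras.
\end{theorem}

\begin{proof}
A $k$-linear equivalence $\Mod(B)\simeq\Mod(A)$ identifies $B$ with $\End_A(M)$ as an associative dg $k$-algebra. By Theorem~\ref{thm:main}, the morphism of dg $k$-algebras $A\to\End_A(M)$ is a quasi-isomorphism. We conclude with the theorem just quoted. The converse is clear.
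\end{proof}

\begin{corollary}\label{cor:tensor}
Let $\mathcal C$ be a presentable stable $k$-linear category. Any two $k$-linear presentably symmetric monoidal structures on $\mathcal C$ whose units are compact generators are related by a $k$-linear symmetric monoidal equivalence.
\end{corollary}

\begin{proof}
Each structure identifies $\mathcal C$ with the symmetric monoidal category of modules over the commutative $k$-algebra of endomorphisms of its unit \cite[Proposition~7.1.2.7]{HA}. Theorem~\ref{thm:cdga} applies to these two algebras.
\end{proof}

\section{A counterexample in positive characteristic}

We fix a prime $p$, write $\FF=\FF_p$, and choose two powers $q,r>1$ of $p$. This section is independent of the previous ones. We construct a Verschiebung endomorphism by Koszul duality and add it to the Frobenius.

\subsection{Graded bialgebras}
By a \emph{bialgebra} in a symmetric monoidal category, we mean a commutative algebra with the structure of a commutative monoid in the opposite of the category of commutative algebras. This notion is self-dual \cite[Section~3.3]{Ell}. Bialgebras form a semiadditive category, whose direct sum is the tensor product and whose zero object is the unit. The sum of two morphisms is $\alpha+\beta=\mu\circ(\alpha\otimes\beta)\circ\Delta$.

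\medskip

Colimits of bialgebras are computed on the underlying commutative algebras. Over $\FF$, the cofibre of $H\to H'$ is therefore $\FF\otimes_HH'$, and the suspension of $H$ is $\BAR H=\FF\otimes_H\FF$. The functor $\BAR$ preserves cofibres and sums of morphisms. We use the same notation over other base rings.

\medskip

Let $\mathcal V$ be the symmetric monoidal category of $\FF$-modules with an additional grading by \emph{weights} $w\geqslant0$, which are perfect in each weight. Weightwise duality $D$ is a symmetric monoidal anti-equivalence of $\mathcal V$.

\begin{definition}[Connected bialgebra]
A bialgebra in $\mathcal V$ is \emph{connected} if its weight $0$ part is $\FF$. We denote their category by $\mathcal H$.
\end{definition}

The normalised bar construction of a connected algebra is finite in each weight, so $\mathcal H$ has cofibres. The functor $D$ is an anti-equivalence of $\mathcal H$, so $\mathcal H$ also has fibres. The next lemma is a form of Eilenberg--Moore convergence.

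\begin{lemma}\label{lem:dual}
Every cofibre sequence in $\mathcal H$ is a fibre sequence. Consequently, $D$ sends cofibre sequences to cofibre sequences.
\end{lemma}

\begin{proof}
For a morphism $\gamma\colon G\to G'$ in $\mathcal H$, let $C^\bullet(\gamma)=G\otimes G'^{\otimes\bullet}$ be the dual of the bar construction which computes $\cof(D\gamma)$. Then $\fib(\gamma)=\Tot C^\bullet(\gamma)$, where the totalisation is computed on underlying graded modules. The map from $\Tot$ to the $n$-th partial totalisation is an equivalence in weights $\leqslant n$.

Let $H\to H'\xrightarrow{\gamma}H''$ be a cofibre sequence. It gives a cofibre sequence of arrows
\[(H\to\FF)\longrightarrow(H'\to H'')\longrightarrow(H''\xrightarrow{\id}H'')\ .\]
Applying $C^\bullet$, we see that $C^\bullet(\gamma)$ is a cosimplicial $H$-algebra with $\FF\otimes_HC^\bullet(\gamma)\simeq C^\bullet(\id)$. The functor $\FF\otimes_H-$ is exact and preserves modules concentrated in weights $>n$. So it commutes with this totalisation, and
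\[\FF\otimes_H\fib(\gamma)\simeq\fib(\id)=\FF\ .\]
The cone $X$ of the map of $H$-modules $H\to\fib(\gamma)$ thus satisfies $\FF\otimes_HX=0$. The lowest non-zero weight part of a module survives in this tensor product, so $X=0$.
\end{proof}

\subsection{Frobenius and Verschiebung}
Let $\FF[t]$ be the strict polynomial bialgebra on a primitive generator of degree $-2$.

\begin{proposition}\label{prop:V}
The bialgebra $\FF[t]$ in $\Mod(\FF)$ has an endomorphism $V$ such that $V(t)=0$ in $\pi_{-2}$ and such that $\cof(\BAR V)\simeq\FF^{\oplus q}$ as an $\FF$-module.
\end{proposition}

\begin{proof}
Let $S=\FF[x]\in\mathcal H$, with $x$ primitive of degree $0$ and weight $1$, and let $S'=\FF[x^q]$. The inclusion $S'\to S$ has cofibre $C=\FF[x]/(x^q)$. Its Puppe sequence contains a cofibre sequence
\[\BAR C\longrightarrow\BAR^2S'\longrightarrow\BAR^2S\ .\]
Set $T=D\BAR^2S$ and $T'=D\BAR^2S'$, and let $V\colon T\to T'$ be the dual of the second map.

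The Hopf algebra $\pi_*\BAR^2S$ is the divided power algebra on a class of degree $2$ and weight $1$ \cite{Car55}. So $\pi_*T=\FF[t]$, with $t$ of weight $1$. The objects of $\mathcal V$ whose weight $w$ part is concentrated in degree $-2w$ form a full symmetric monoidal subcategory with discrete mapping spaces. Hence a bialgebra in this subcategory is determined by its homotopy groups, and $T$ is the strict bialgebra $\FF[t]$.

The bialgebra $S'$ is obtained from $S$ by multiplying all weights by $q$, and so $T'$ is obtained from $T$ in the same way. After forgetting weights, $V$ is therefore an endomorphism of $\FF[t]$. It kills $t$ because $T'$ vanishes in weight $1$.

By Lemma~\ref{lem:dual}, we have $\cof(V)\simeq D\BAR C$. The same lemma, applied to $C\to\FF\to\BAR C$, gives $\BAR D\BAR C\simeq DC$. Thus $\cof(\BAR V)\simeq DC$, which has dimension $q$ and is concentrated in degree $0$.
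\end{proof}

Let $\kappa=\FF[v^{\pm1}]$ be the strict commutative dg algebra with $|v|=2$ and zero differential. The substitution $z=vt$ gives an isomorphism of strict bialgebras over $\kappa$:
\[H=\kappa\otimes\FF[z]\cong\kappa\otimes\FF[t]\ ,\qquad|z|=0\ .\]
The first description equips $H$ with the Frobenius endomorphism $F$, given by $z\mapsto z^r$. The second one equips it with the endomorphism $V$.

\begin{definition}[The kernel of $F+V$]
We denote by $A$ the cofibre of $F+V\colon H\to H$ in the category of bialgebras over $\kappa$.
\end{definition}

The Frobenius alone determines the homotopy groups of $A$, while the Verschiebung alone determines those of its bar construction.

\begin{proposition}\label{prop:A}
We have $\pi_*A\cong(\pi_*\kappa)[z]/(z^r)$ and $\kappa\otimes_A\kappa\simeq\kappa^{\oplus q}$.
\end{proposition}

\begin{proof}
Since $z$ is primitive and $V(z)=0$, the map $F+V$ sends $z$ to $z^r$ on homotopy groups. It makes $\pi_*H$ a free module over itself, which gives the first statement.

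The algebra $\kappa\otimes_A\kappa=\BAR A$ is the cofibre of $\BAR F+\BAR V$. The map $\BAR F$ is obtained by base change from the map of weight graded commutative algebras
\[\BAR\FF[z^r]\longrightarrow\BAR\FF[z]\ ,\]
where $z$ has weight $1$. The target is concentrated in weights $0$ and $1$, and the source in weights $0$ and $r$. Discarding the weights $\geqslant2$ is left adjoint to the inclusion of the algebras concentrated in weights $\leqslant1$. So this map factors through the counit, as a map of commutative algebras.

The formula for the sum of two morphisms now shows that $\BAR F+\BAR V$ and $\BAR V$ are homotopic as maps of commutative algebras. Their cofibres have the same underlying algebra, and Proposition~\ref{prop:V} gives the second statement.
\end{proof}

\subsection{The Morita equivalence}

\begin{lemma}\label{lem:generator}
The module $\kappa$, on which $A$ acts through the counit, is a compact generator of $\Mod(A)$.
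\end{lemma}

\begin{proof}
Since $z\in\pi_0A$ is nilpotent, $A$ lies in the thick subcategory generated by the cone $A/z$. This cone is the underlying module of the cofibre of the morphism of bialgebras $H\to A$, which is $\BAR H$. The Postnikov filtration of $\BAR\FF[z]$ shows that $\BAR H$ is an extension of $\kappa$ by $\kappa[1]$ as a module over itself, hence over $A$. So $A\in\thick_A(\kappa)$, and $\kappa$ is a generator.

Consider the $A$-modules $Z$ for which the functor $X\mapsto\Hom_A(\kappa,X\otimes_AZ)$ preserves direct sums. They form a thick subcategory. It contains $\kappa$, because
\[\Hom_A(\kappa,X\otimes_A\kappa)\simeq\Hom_\kappa(\kappa\otimes_A\kappa,X\otimes_A\kappa)\]
and $\kappa\otimes_A\kappa$ is perfect over $\kappa$. So it contains $A$, which means that $\kappa$ is compact.
\end{proof}

\begin{theorem}\label{thm:counter}
The algebra $B=\End_A(\kappa)$ has the structure of a commutative $\kappa$-algebra, and there is a $\kappa$-linear equivalence $\Mod(A)\simeq\Mod(B)$. The underlying $\kappa$-modules of $A$ and $B$ are $\kappa^{\oplus r}$ and $\kappa^{\oplus q}$. For $q\neq r$, the finite groups $\pi_0A$ and $\pi_0B$ have different orders.
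\end{theorem}

\begin{proof}
With extension of scalars, $R\mapsto\Mod(R)$ is a symmetric monoidal functor from commutative $\kappa$-algebras to $\kappa$-linear presentable categories \cite[Section~4.8.5]{HA}. Its values are dualisable and self-dual, and the dual of extension of scalars is restriction. With restriction, it therefore defines a symmetric monoidal functor on the opposite category of commutative $\kappa$-algebras.

The bialgebra $A$ is a commutative monoid in this opposite category. So $\Mod(A)$ acquires a $\kappa$-linear symmetric monoidal structure, the convolution product, whose unit is the restriction of $\kappa$ along the counit. This unit is a compact generator by Lemma~\ref{lem:generator}. Hence its endomorphism algebra $B$ is commutative and $\Mod(A)\simeq\Mod(B)$, by \cite[Proposition~7.1.2.7]{HA}. Finally, $B\simeq\Hom_\kappa(\kappa\otimes_A\kappa,\kappa)$, and Proposition~\ref{prop:A} gives both ranks.
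\end{proof}

\begin{remark}
The index theorem fails for this algebra. For $Y=\kappa$ and $N=A$, the two sides of its formula are $1$ and $qr$.
\end{remark}

\begin{remark}\label{rem:smooth}
The algebra $A^e=A\otimes_\kappa A$ lies in $\thick_{A^e}(\kappa)$, and $A\otimes_{A^e}\kappa\simeq\kappa\otimes_A\kappa$ is perfect over $\kappa$. The last paragraph of the proof of Lemma~\ref{lem:generator} then shows that $A$ is a perfect $A^e$-module. So $A$ is smooth and proper over $\kappa$, although $\pi_0A$ is not reduced.
\end{remark}

\appendix

\section{Proof of Proposition \ref{prop:points}}\label{app}

We begin with the rational case. The construction by cell attachments follows Mathew \cite{Mat17} and Burklund--Schlank--Yuan \cite{BSY22}.

\begin{lemma}\label{lem:rational}
Let $P\in\Perf(A)$ be such that $P\otimes\QQ\neq0$. There is a morphism $A\to K$ to a graded field such that $P\otimes_AK\neq0$.
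\end{lemma}

\begin{proof}
Call a rational commutative $A$-algebra $A'$ \emph{good} if $P\otimes_AA'\neq0$. This means that the unit of $\pi_0\big(\End_A(P)\otimes_AA'\big)$ is non-zero, so good algebras are closed under filtered colimits. The algebra $A\otimes\QQ$ is good.

Let $A'$ be good and let $x\in\pi_*A'$ be homogeneous. Let $A''=A'\otimes_{\Sym(\QQ x)}\QQ$, in which $x$ becomes zero. If $x$ is odd, then $A'$ is an extension of two shifts of $A''$, so $A''$ is good. If $x$ is even, then $A''$ is the cone of $x$. In this case, either $A''$ is good, or $x$ acts invertibly on $P\otimes_AA'$ and $A'[x^{-1}]$ is good.

By transfinite iteration, $A'$ maps to a good algebra in which every homogeneous element of $\pi_*A'$ becomes zero or invertible. Repeating this countably many times and taking the colimit produces $K$.
\end{proof}

For positive heights we use two theorems.
\begin{enumerate}
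\item A non-zero ring spectrum has non-zero $K(n)$-homology for some prime $p$ and some $0\leqslant n\leqslant\infty$, where $K(0)=\QQ$ and $K(\infty)=\FF_p$ \cite[Theorem~3]{HS98}.
\item The geometric points of a $T(n)$-local commutative ring spectrum form a set. They are equivalence classes of morphisms to Lubin--Tate theories over algebraically closed fields. A morphism of $T(n)$-local commutative ring spectra which is surjective on geometric points detects the tensor nilpotence of maps between compact $T(n)$-local modules \cite[Theorems~B and~C]{BSY22}.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:points}]
Apply (1) to $\End_A(P)$, which lies in $\thick_A(P)$. We get $P\otimes K(n)\neq0$ for some $p$ and $n$. The hypothesis on $A$ excludes $n=\infty$, and Lemma~\ref{lem:rational} treats $n=0$.

Let $0<n<\infty$ and let $W$ be a finite spectrum of type $n$. Then $X=L_{T(n)}(P\otimes W)$ is a non-zero compact $T(n)$-local module over $L_{T(n)}A$. It is dualisable, so its tensor powers are non-zero and its identity is not tensor nilpotent.

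Choose a representative $L_{T(n)}A\to R_i$ of each geometric point. The morphism $L_{T(n)}A\to\prod_iR_i$ is surjective on geometric points. By (2), the base change of $X$ along it is non-zero. Since $P$ is perfect, it follows that
\[\prod_i\,(P\otimes_AR_i)\simeq P\otimes_A\prod_iR_i\neq0\ .\]
So $P\otimes_AR_i\neq0$ for some $i$.
\end{proof}

\end{document}
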